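\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{cor}[definition]{Corollary}

\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakq}{\mathfrak{q}}
\newcommand{\rmF}{\mathrm{F}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\lp}[1]{(\!(#1,\Delta)\!)}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Gal}{Gal}
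\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\FCC}{FCC}
\DeclareMathOperator{\Tr}{Tr^{Br}}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rank}{rank}

\title[F-characteristic cycle of a clean sheaf]{F-characteristic cycle of a clean sheaf\\ on an arithmetic scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Swan conductor of the cohomology of a sheaf with clean ramification on a regular proper scheme over a discrete valuation ring of mixed characteristic. The rank and the dimension are arbitrary. The conductor is obtained by intersecting the 0-section of an FW-cotangent bundle with an explicit cycle, built from refined Swan conductors and characteristic forms. This extends Ooe's formula for a rank~$1$ sheaf on an arithmetic surface.

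We deduce the formula from an equality of 0-cycle classes. Its rank~$1$ case is the equality between the Swan class and Kato's class that Kato and Saito conjectured, and proved for surfaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:1}

Let $K$ be a complete discrete valuation field of characteristic $0$ whose residue field $F$ is perfect of characteristic $p>0$. Let $X$ be a connected regular scheme of dimension $d$, faithfully flat, separated and of finite type over $S=\Spec\calO_K$. Let $j\colon U\to X$ be the complement of a divisor $D$ with simple normal crossings. Let $\calF$ be a smooth sheaf of rank $n$ on $U$, with coefficients in a finite field $\Lambda$ of characteristic different from $p$. We keep this notation throughout.

Kato and Saito \cite{KS13} attached to $\calF$ a 0-cycle class $\Sw_U\calF$, the Swan class. It is supported on the union $\Sigma$ of the components of $D$ along which $\calF$ is wildly ramified. For $X$ proper and $U\subset X_K$, they proved
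\begin{equation}\label{eq:KS}
\deg\Sw_U\calF=\Sw_K(X_{\overline K},j_!\calF)-n\cdot\Sw_K(X_{\overline K},j_!\Lambda),
\end{equation}
where $\Sw_K$ is the alternating sum of the Swan conductors of the cohomology groups \cite[Corollary 7.5.3]{KS13}. The Swan class is defined on an alteration that trivializes $\calF$, and one wants to compute it from the ramification of $\calF$ along $D$.

For a clean sheaf of rank $1$, Kato \cite{Ka94} defined an explicit class $c_\calF$. Kato and Saito conjectured that it equals the Swan class and proved this for $d\le2$; see \cite[Conjecture 8.3.1 and Theorem 8.3.7]{KS13}. Ooe \cite{Oo25} defined the F-characteristic cycle for $d=2$ and $n=1$, and he deduced from their theorem that it computes the right-hand side of \eqref{eq:KS}.

We treat arbitrary $d$ and $n$. We fix a union $D'$ of components of $D$, and we measure the ramification by refined Swan conductors along $D'$ and by characteristic forms along the other components. Roughly speaking, $\calF$ is \emph{$D'$-clean} if it locally splits according to its slopes and these forms vanish nowhere (Definition~\ref{def:clean}). In rank $1$, this is Kato's cleanness for $D'=D$, and it is Ooe's non-degeneracy for $D'=\emptyset$. We extend the definition of $c_\calF$ to such sheaves. If $D'=D$ and $\calF$ has a single slope $r_i$ along each component $D_i$, it reads
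\[
c_\calF=n\cdot\left\{c(\Omega^1_{X/S}(\log D))^*(1+R)^{-1}\cap[R]\right\}_{\dim0},\qquad R=\sum r_iD_i .
\]

\begin{thm}[\textit{cf.} Theorem~\ref{thm:comp}]\label{thm:A}
If $\calF$ is $D$-clean, then $\Sw_U\calF=c_\calF$ in $\CH_0(\Sigma)\otimes\mathbf C$.
\end{thm}

For $n=1$, this is the comparison conjectured by Kato and Saito, in every dimension.

For a $D'$-clean sheaf, we define a $d$-cycle on the FW-cotangent bundle with logarithmic poles along $D'$ by
\begin{equation}\label{eq:FCC}
\FCC^w_{D'}\calF=(-1)^{d-1}\Bigl(\sum_{i,\psi}r_\psi n_\psi[L_\psi]-n\sum_{J}p^{\#J-1}[\rmF^*T^*_{D_J}X]\Bigr).
\end{equation}
Here $\psi$ runs through the non-trivial characters of the graded ramification groups along $D_i$ that occur in $\calF$. The numbers $r_\psi$ and $n_\psi$ are the slope and the multiplicity of $\psi$, and $L_\psi$ is the line spanned by its refined Swan conductor or characteristic form. The index $J$ runs through the non-empty sets of components of $D$ not contained in $D'$, and $D_J$ is their intersection. The cycle \eqref{eq:FCC} plays the role of $\FCC j_!\calF-n\cdot\FCC j_!\Lambda$.

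\begin{thm}[Theorem~\ref{main}]\label{thm:B}
Assume that $X$ is proper, that $U\subset X_K$ and that $\calF$ is $D'$-clean. Then the intersection number with the 0-section is
\[
\left(\FCC^w_{D'}\calF,\,0\right)_{FT^*X(\log D')}=p^{d-1}\cdot\left(\Sw_K(X_{\overline K},j_!\calF)-n\cdot\Sw_K(X_{\overline K},j_!\Lambda)\right).
\]
If $\calF$ is only assumed to become clean after a modification of $X$ outside $U$, the same formula holds for a canonical cycle class $\FCC^w\calF$ on $FT^*X$.
\end{thm}

For $d=2$ and $n=1$, such a modification exists by \cite[Theorem 4.1]{Ka94}, and we recover \cite[Theorem 1.3]{Oo25}. (We read that theorem with the hypothesis $U\subset X_K$ of the formula \eqref{eq:KS}, on which it rests.) Every sheaf is $D$-clean outside a closed subset of codimension at least $2$, but we do not prove that a clean model exists in general. In the case of good reduction, the freedom in the rank allows us to compute all the slopes of the alternating sum of the cohomology groups (Corollary~\ref{cor:slope}).

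For varieties over a perfect field $k$, the analogue of Theorem~\ref{thm:A} for the characteristic class was proved by Abbes and Saito \cite{AS07} in rank $1$ and by Saito \cite{Sa09} for isoclinic sheaves. Conductor formulas in equal characteristic were obtained by Tsushima \cite{Ts11} and Hu \cite{Hu15}. Our notion of cleanness is modelled on \cite{AS11}, the use of a partial log structure on \cite{Ya22}, and the shape of \eqref{eq:FCC} on \cite[Theorem 7.14]{Sa17} and \cite{Oo25}. Ooe and Takeuchi \cite{OT26} recently constructed the singular support in mixed characteristic. We neither use it nor compare \eqref{eq:FCC} with it.

The idea of Abbes and Saito is to kill the ramification on a dilatation of $X\times_kX$. This product is not available in mixed characteristic. We instead embed an alteration $Y$ of $X$ in a log smooth $X$-scheme $Q$ and take a dilatation $Z$ of $Q$ along $Y$. Along the divisors of $Y$ that dominate a component of $D$, the pullback of $\calF$ to $Z$ is unramified by the definition of the ramification groups. A negativity argument gives the same conclusion along the exceptional divisors. By cleanness, the resulting coverings of the fibers of $Z$ are unions of affine spaces. The vanishing of their Chow groups removes the traces from the definition of the Swan class, and what remains is a computation on a projective bundle.

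The paper is organized as follows. In Section~\ref{sec:2}, we define clean sheaves and the class $c_\calF$. In Section~\ref{sec:3}, we construct the dilatation and study the pullback of $\calF$ to it. In Section~\ref{sec:4}, we compare $c_\calF$ with the Swan class. In Section~\ref{sec:5}, we prove Theorem~\ref{thm:B} and give two examples.

Chow groups have complex coefficients, and they are graded so that a closed point of the closed fiber has dimension $0$. We use intersection theory as in \cite{Fu98}, and as in \cite{St} for non-separated schemes. For a separated scheme of finite type over $F$, we identify $\CH_0$ with the group $F_0G\otimes\mathbf C$ of \cite{KS13}. We enlarge $\Lambda$ and fix an injection $\Fp\to\Lambda^\times$. The Artin--Schreier sheaf of a function $\lambda$ is denoted by $\calL_\lambda$.

\section{Clean sheaves}\label{sec:2}

In this section, we recall the refined Swan conductor and the characteristic form, and we define the class $c_\calF$.

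\subsection{FW-differentials with logarithmic poles}
Let $T$ be a connected regular scheme, flat and of finite type over $S$. Let $E\subset T$ be a divisor with simple normal crossings whose components have local equations $t_l$. The sheaf $F\Omega^1_T$ of Frobenius--Witt differentials, restricted to $T_F$, is locally free of rank $\dim T$. At a closed point, the universal derivation $w$ sends a regular system of parameters to a basis; see \cite{Sa22}.

We define $F\Omega^1_T(\log E)$ by adjoining generators $w\log t_l$ with the relations $wt_l=t_l^p\,w\log t_l$. Under a change of equation, we put $w\log(ut_l)=u^{-p}wu+w\log t_l$. This sheaf is locally free of rank $\dim T$ on $T_F$ and is functorial for morphisms of log schemes. The associated vector bundle on $T_F$ is denoted by $FT^*T(\log E)$.

On a perfect scheme over $T_F$, we write $\calT_T$ for the dual of the pullback of $F\Omega^1_T(\log E)$ by the inverse of the Frobenius $\rmF$. Accordingly, we put
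\[
c_k(\calT_T)=(-p)^{-k}c_k(F\Omega^1_T(\log E)).
\]
On a component $E_l\subset T_F$, the surjection $F\Omega^1_T(\log E)\to\rmF^*\Omega^1_{T/S}(\log E)$ is an isomorphism because the ranks agree. The sheaf $\mathcal{T}or_1(\Omega^1_{T/S}(\log E),\calO_{E_l})$ is a trivial line bundle. Hence $c(\calT_T)=c(\Omega^1_{T/S}(\log E))^*$ on $E_l$, where $c^*=\sum(-1)^kc_k$.

\subsection{Refined Swan conductor and characteristic form}
Write $D=\bigcup_{i\in I}D_i$ and $D'=\bigcup_{i\in I'}D_i$, and let $s_i$ be a local equation of $D_i$. We assume that $D'$ contains the components meeting $X_K$. The bundle $\calT_X$ is always formed with respect to $D'$.

For $D_i\subset X_F$, let $K_i$ be the fraction field of the henselization at the generic point of $D_i$, and let $\overline F_i$ be the residue field of $\overline K_i$. We use the ramification filtration of \cite{AS02}, the logarithmic one if $i\in I'$ and the non-logarithmic one otherwise. The following is due to Saito \cite{Sa12,Sa23}; see \cite[Sections 2 and 3]{Oo25} for this form of the construction.

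\begin{thm}\label{thm:saito}
Let $r$ be a rational number, with $r>0$ if $i\in I'$ and $r>1$ otherwise. Let $L_0/K_i$ be a finite Galois extension whose group $G_0$ satisfies $G_0^{r+}=1$. Let $\Spec\calO_{L_0}\to Q_0$ be a minimal exact immersion into a log smooth scheme over $\calO_{K_i}$ if $i\in I'$, and a minimal immersion into a smooth scheme otherwise.

Let $K'\supset L_0$ be a sufficiently large finite Galois extension of $K_i$, and let $\varpi\in K'$ have valuation $r$. Let $Q_0^{[r]}$ be the dilatation of $Q_0\otimes\calO_{K'}$ obtained by dividing the equations of $\Spec\calO_{L_0}$ by $\varpi$, and let $Q_0^{(r)}$ be its normalization. Let $\Phi\to\Theta$ be the connected components of the reduced geometric closed fibers of $Q_0^{(r)}\to Q_0^{[r]}$ determined by the inclusion $L_0\to K'$.
\begin{enumerate}
\item The scheme $\Theta$ is the normal space of the immersion. The group $G_0^r$ is an $\Fp$-vector space, and $\Phi$ is a $G_0^r$-torsor over $\Theta$. Its fiber at the origin is the $G_0^r$-orbit of the inclusion $L_0\to K'$.
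\item For a non-trivial character $\psi$ of $G_0^r$, the pushout of $\Phi$ by $\psi$ is the Artin--Schreier covering of a non-zero linear form on $\Theta$. The pullback of this form to $\calT_{Q_0}$ comes from an element $\ch(\psi)(\varpi)$ of $\calT_X^\vee\otimes\overline F_i$. This defines a linear map
\[
\ch(\psi)\colon\frakm^r_{\overline K_i}/\frakm^{r+}_{\overline K_i}\longrightarrow\calT_X^\vee\otimes\overline F_i
\]
that is independent of the choices.
\end{enumerate}
\end{thm}

The map $\ch(\psi)$ is the refined Swan conductor if $i\in I'$ and the characteristic form otherwise.

Let $\calS_i$ be the set of slopes of $\calF$ along $D_i$. It is $\{0\}$ if $D_i$ meets $X_K$. We assume from now on that all slopes are greater than $1$ for $i\notin I'$, that is, $\calF$ is totally wildly ramified along these components. There is no condition if $D'=D$.

For $x\in X$, put $I_x=\{i\mid x\in D_i\}$ and $\calS_x=\prod_{i\in I_x}\calS_i$. Let $A$ be a strict henselization of $\calO_{X,x}$, and let $\overline A$ be its integral closure in an algebraic closure of $\Frac A$. The ring $\overline A$ is local. For $r\in\calS_x$, choose a root $s^r=\prod s_i^{r_i}\in\overline A$. A prime $\frakq$ of $\overline A$ above $(s_i)$ determines ramification groups along $D_i$ and identifies $\overline F_i$ with $\Frac(\overline A/\frakq)$.

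\begin{definition}\label{def:clean}
We say that $\calF$ is \emph{$D'$-clean} if, for every $x\in X$, its pullback to $\Spec A\times_XU$ is a direct sum $\bigoplus_{r\in\calS_x}\calF_{x,r}$ with the following properties.
\begin{enumerate}
\item For $i\in I_x$, every slope of $\calF_{x,r}$ along $D_i$ is equal to $r_i$.
\item Assume $r_i>0$. Let $\frakq$ be a prime above $(s_i)$, and let $\psi$ be a character of the ramification group of index $r_i$ at $\frakq$ that occurs in $\calF_{x,r}$. Then $\omega_\psi=\ch(\psi)(s^r)$ belongs to $\calT_X^\vee\otimes\overline A/\frakq$ and does not vanish at the closed point.
\end{enumerate}
\end{definition}

Suppose $n=1$. For $D'=D$, this is the cleanness of \cite{Ka94}, by \cite[Theorem 7.1]{Ka89} and \cite[Theorems 1.3 and 1.5]{KS19}. For $D'=\emptyset$, it is the non-degeneracy of \cite[Definition 6.2]{Oo25}. In the rest of the paper, $\calF$ is $D'$-clean unless stated otherwise.

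The decomposition is unique by (1). If $x$ is a specialization of $\xi$, we write $r'\mapsto r$ for the projection $\calS_x\to\calS_\xi$. By uniqueness, $\calF_{\xi,r}$ is the pullback of $\bigoplus_{r'\mapsto r}\calF_{x,r'}$.

\subsection{The 0-cycle class}
The slopes do not define a single divisor on $X$. They do on a non-separated scheme, which we now introduce. Take a copy of $X$ for each $r\in\prod_{i\in I}\calS_i$, and glue the copies indexed by $r$ and $r'$ along the complement of $\bigcup_{r_i\ne r'_i}D_i$. We obtain a scheme $X^\natural$ whose points are the pairs $(x,r)$ with $r\in\calS_x$. The map $X^\natural\to X$ is a local isomorphism, and it is an isomorphism over $U$. The divisors $\sum r_iD_i$ glue to a $\mathbf Q$-divisor $R$ on $X^\natural$. Its pullbacks are also denoted by $R$.

For $T$ of finite type over $X$, put $T^\natural=T\times_XX^\natural$. A \emph{weight} is a function $\rho\colon T^\natural\to\mathbf C$ such that
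\[
\rho(\xi,r)=\sum_{r'\mapsto r}\rho(t,r')
\]
whenever $t\in T$ is a specialization of $\xi\in T$. For example, $\mu(x,r)=\rank\calF_{x,r}$ defines a weight on every $T^\natural$.

\begin{lemma}\label{lem:weight}
For a weight $\rho$, the assignment $[\overline{\{(\xi,r)\}}]\mapsto\rho(\xi,r)[\overline{\{\xi\}}]$ defines a map $\rho_*\colon\CH_k(T^\natural)\to\CH_k(T)$. If $\rho$ vanishes on a closed subset, then $\rho_*$ factors through the restriction to its complement.
\end{lemma}

\begin{proof}
The closure of $(\xi,r)$ consists of the pairs $(t,r')$ with $t\in\overline{\{\xi\}}$ and $r'\mapsto r$, and its projection to $\overline{\{\xi\}}$ is a local isomorphism. Hence $\rho_*\dv(h)=\rho(\xi,r)\dv(h)$ for $h\in k(\xi)^\times$. The second assertion follows from the localization sequence.
\end{proof}

\begin{definition}\label{def:c}
We put $c_\calF=\mu_*\{c(\calT_X)(1+R)^{-1}\cap[R]\}_{\dim0}\in\CH_0(\Sigma)$.
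\end{definition}

If each $\calS_i$ has one element, then $X^\natural=X$, and for $D'=D$ we get the expression in the introduction.

\section{Dilatation}\label{sec:3}

In this section, we construct a regular scheme $Z$ over $X^\natural$ on which the sheaves $\calF_{x,r}$ become unramified.

\subsection{Construction}
Let $V\to U$ be the connected Galois covering whose group $G$ acts faithfully on the representation $M$ corresponding to $\calF$. By \cite{dJ96}, applied to a compactification, we may choose an alteration $g\colon Y\to X$ with the following properties.
\begin{itemize}
\item The scheme $Y$ is connected, regular and quasi-projective over $S$, and $E=g^{-1}(D)_{\rm red}=\bigcup E_l$ has simple normal crossings.
\item The map $Y_U\to U$ is given with a factorization through $V$.
\item Locally on $X$, the function field of $Y$ contains roots $s_i^{r_i}$ for all $r_i\in\calS_i$.
\end{itemize}
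We write $g^*D_i=\sum e_{il}E_l$ and $Y_\Sigma=g^{-1}(\Sigma)$. On $Y^\natural$, the divisor $R$ has integral coefficients. Let $Y_R\subset Y^\natural$ be its support.

The pullback of $\calF$ to $Y_U$ is constant with value $M$. For $y\in Y$, the sheaves $\calF_{g(y),r}$ therefore define a decomposition $M=\bigoplus_rM_{y,r}$. If $y$ is a specialization of $\eta$, then
\begin{equation}\label{eq:M}
M_{\eta,r}=\bigoplus_{r'\mapsto r}M_{y,r'}.
\end{equation}

Choose a closed immersion of $Y$ into a product $P$ of projective spaces over $X$ such that each $\calO_Y(E_l)$ extends to a line bundle $\calM_l$ on $P$. Let $Q$ be the $P$-scheme classifying sections $t_l$ of $\calM_l$ and isomorphisms $v_i\colon\calO(D_i)\to\bigotimes_l\calM_l^{\otimes e_{il}}$, for $i\in I'$, such that
\[
v_is_i=\prod_lt_l^{e_{il}}.
\]
Define $Q^{\log}\to Q$ in the same way, with $I$ in place of $I'$. Near a point of $Q$, the $t_l$ vanishing at that point cut out a subscheme of the expected codimension that is smooth over an intersection of components of $D'$. Hence $Q$ is regular and $\prod t_l$ defines a divisor with simple normal crossings. The same holds for $Q^{\log}$.

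The scheme $Y$ is a closed subscheme of both $Q$ and $Q^{\log}$, and $t_l$ cuts out $E_l$ on it. Let $\calI$, $N$ and $m$ be the ideal, the normal bundle and the codimension of $Y$ in $Q$.

For a scheme $T$ over $Q^{\log}$, let $W_T$ be the scheme over $T\times_XP$ classifying isomorphisms between the two pullbacks of each $\calM_l$. This is the log product of $T$ and $Q^{\log}$ over $X$. The projection $p_1\colon W_T\to T$ is smooth of relative dimension $m$ and has a diagonal section $\Delta$. Its normal bundle is the pullback of the relative log tangent bundle $\calT_{Q/X}$. Transporting $(t_l,v_i)$ by the isomorphisms gives a second projection $p_2\colon W_T\to Q^{\log}$.

On the perfection of $Y_F$, we have exact sequences
\begin{equation}\label{eq:seq}
0\to\calT_Y\to\calT_Q\to N\to0,\qquad 0\to\calT_{Q/X}\to\calT_Q\to\calT_X\to0,
\end{equation}
where $\calT_Y$ and $\calT_Q$ are formed with respect to $\prod t_l$. Indeed, the dual sequences are right exact by \cite[Section 2]{Sa22} and the definition of the log poles, and the ranks add up.

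On the copy of $Q^{\log}$ in $(Q^{\log})^\natural$ indexed by $r$, put $t^R=\prod_lt_l^{\sum_ir_ie_{il}}$. We define the dilatation
\[
Z=\Spec\calO_{(Q^{\log})^\natural}[\calI/t^R].
\]
Let $f_1,\dots,f_m$ be local generators of $\calI$. Together with the $t_l$ vanishing at a given point of $Y$, they form part of a regular system of parameters. Hence $\calO_Q[z_1,\dots,z_m]/(f_k-t^Rz_k)$ is regular, and $\prod t_l$ has simple normal crossings on it. For $i\notin I'$, the element $s_i$ is congruent modulo $\calI$ to a unit times $\prod t_l^{e_{il}}$. Since $r_i>1$, the quotient $s_i/\prod t_l^{e_{il}}$ lies in this ring and agrees with that unit at every point where $z=0$ or $t^R=0$. The scheme $Z$ is locally the open subscheme where these quotients are invertible.

It follows that $Z$ is regular and that $Z-Z_U$ is the divisor $\prod t_l=0$. The equation $z=0$ defines a regular immersion $\delta\colon Y^\natural\to Z$ with normal bundle $N(-R)$. The reduced subscheme $t^R=0$ of $Z$ is the vector bundle $N(-R)|_{Y_R}$, and it maps to $(Q^{\log})^\natural$ through the projection to $Y_R$.

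Let $H$ be the dilatation of $W_Z$ obtained by dividing the ideal of $\Delta$ by $t^R$. The map $p_1\colon H\to Z$ is smooth, and $p_2$ lifts to $p_2\colon H\to Z$. Both are morphisms over $X$. Over $Y_R$, they are the linear maps
\begin{equation}\label{eq:transl}
N(-R)\oplus\calT_{Q/X}(-R)\longrightarrow N(-R),\qquad p_1(a,b)=a,\quad p_2(a,b)=a+\bar b,
\end{equation}
where $\bar b$ is the image of $b$ under $\calT_{Q/X}\to N$.

Finally, let $Q'$ be the normalization of $Q^{\log}$ in $Q^{\log}_U\times_UV$. The map $Y_U\to V$ defines a lifting $\iota\colon Y\to Q'$. We write $G_y\subset G$ for the inertia group at $\iota(y)$. It preserves each $M_{y,r}$.

\subsection{Killing of ramification}

\begin{prop}\label{prop:kill}
Let $(y,r)$ be a point of $Y^\natural$, and put $x=g(y)$.
\begin{enumerate}
\item The pullback of $\calF_{x,r}$ to $Z$ is unramified at $\delta(y,r)$. If $r\ne0$, it is unramified along the whole fiber of $N(-R)$ at $(y,r)$.
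\item If $r\ne0$, the restriction of its extension to the geometric fiber is $\bigoplus_\lambda M^\lambda\otimes\calL_\lambda$. Here the $\lambda$ are non-zero linear forms, $M_{y,r}=\bigoplus M^\lambda$ is the stalk at the origin, and each $M^\lambda$ is stable under $G_y$.
\end{enumerate}
\end{prop}

For the rest of this section, we put $\calG=\calF_{x,r}$ and make the base change by the map $\Spec A\to X^\natural$ defined by $(x,r)$, keeping the same letters. We replace $Y$ by the connected component containing a point above $y$, and we remove the other components from $Q$. The closed fiber $Y_0$ of $Y\to\Spec A$ is then proper and connected. We embed the function field of $Y$ in $\Frac\overline A$, and we trivialize $\calO_Y(R)$ by $s^r$.

\begin{lemma}\label{lem:generic}
Assume $r_i>0$. Let $\frakq$ be a prime of $\overline A$ above $(s_i)$, and let $\bar\eta$ be the geometric generic point of the component of $E$ defined by $\frakq$. Then $\calG$ is unramified along the fiber $Z_{\bar\eta}=N_{\bar\eta}$. The pullback of its extension to $\calT_{Q,\bar\eta}$ is $\bigoplus_\psi M^\psi\otimes\calL_{\omega_\psi}$, where $M^\psi\subset M_{y,r}$ is the $\psi$-part.
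\end{lemma}

\begin{proof}
Replace $Q$ by its henselization at $\eta$. Then $Y$ becomes $\Spec\calO_L$, and $L$ contains the splitting field $L_0$ of $\calG$ over $K_i$. We use the notation of Theorem~\ref{thm:saito}. Since $Q_0$ is smooth or log smooth and $Y\to Q$ is exact, the map $Y\to\Spec\calO_{L_0}$ extends to $Q\to Q_0$. Let $Z_1$ and $Z_2$ be the normalizations of $Z$ in $Z_U\otimes_{K_i}L_0$ and $Z_U\otimes_{K_i}K'$. The equations of $\Spec\calO_{L_0}$ are divisible by $t^R$ on $Z$. We thus obtain a map $Z_2\to Q_0^{(r)}$ that is equivariant under $\Gal(K'/K_i)$.

Let $Z_1^\circ$ be the connected component of the reduced fiber of $Z_1$ at $\bar\eta$ containing the point defined by $\delta$ and $L_0\subset L$. Let $Z_2^\circ$ be a connected component of the reduced fiber of $Z_2$ above it. Then $Z_2^\circ$ maps to $\Phi$, over the linear map $N_{\bar\eta}\to\Theta$.

The elements of $\calO_{K'}$ and the unit $\varpi/t^R$ are integral over $\calO_{Q^{\log}}$, so they are constant on $Z_2^\circ$. Hence the stabilizer of $Z_2^\circ$ acts trivially on the residue field of $K'$ and on $\Theta$. It therefore acts on $\Phi$ by deck transformations. Looking at the fiber over the origin, we see that its image in $G_0$ lies in $G_0^r$ and that it acts through this image.

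This image is the stabilizer of $Z_1^\circ$. It acts freely on $\Phi$, hence on $Z_1^\circ$. Thus $Z_1\to Z$ is \'etale along the fiber, and the torsor obtained on the fiber is induced from the pullback of $\Phi$. The last assertion follows from Theorem~\ref{thm:saito}(2) and the functoriality of \eqref{eq:seq} for $Q\to Q_0$, the sign in $\calL_\lambda$ being normalized accordingly.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kill}]
(1) Let $V'$ be the Galois covering of $\Spec A\times_XU$ defined by $\calG$, and let $A'$ be the integral closure of $A$ in $V'$. Let $Z_{[k]}$ be the $k$-th infinitesimal neighborhood of $\delta(Y)$. The graded pieces of $\calO_{Z_{[k]}}$ are the vector bundles $\mathrm{Sym}^hN^\vee$, so $\calO_{Z_{[k]}}$ is a subsheaf of $\calO_{Z_{[k]}}[1/t]$, where $t=\prod t_l$. Since $V'$ is \'etale, the map $Y_U\to V'$ extends uniquely to $(Z_{[k]})_U$. This gives maps of $A$-algebras
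\[
\phi_k\colon A'\longrightarrow\Gamma(Y,\calO_{Z_{[k]}}[1/t]).
\]
We show by induction on $k$ that $\phi_k$ takes values in $\calO_{Z_{[k]}}$. This holds for $k=0$ because $Y$ is normal.

Assume it for $k-1$, and let $a\in A'$. The polar part of $\phi_k(a)$ is a section of $\mathrm{Sym}^kN^\vee[1/t]/\mathrm{Sym}^kN^\vee$. Let $\Pi=\sum\pi_lE_l\ge0$ be its divisor of poles.

If $\calG$ is unramified on $Z$ at the generic point of $\delta(E_l)$, then $\pi_l=0$. By Lemma~\ref{lem:generic}, this is so when $E_l$ dominates a component $D_i$ with $r_i>0$. It is also so when $E_l\not\subset Y_R$. Indeed, $\calG$ is then tame along every $D_i$ containing $g(E_l)$. By Abhyankar's lemma, it is tame along the divisor $t_l=0$ of $Z$, and it is trivial on the transversal subscheme $\delta(Y)$. Hence $\Pi$ is exceptional for $g$ and is supported on $Y_R$.

Suppose $\pi_l>0$. The leading term of $\phi_k(a)$ along $E_l$ is a non-zero section of $\mathrm{Sym}^kN^\vee(\Pi)|_{E_l}$, which we regard as a polynomial function on $N|_{E_l}$. Since $p_1$ and $p_2$ are morphisms over $X$, the uniqueness of the extension gives $p_1^*\phi_k(a)=p_2^*\phi_k(a)$ on the $k$-th infinitesimal neighborhood of $Y$ in $H$. By \eqref{eq:transl}, the leading term is invariant under translation by $\calT_{Q/X}$. By \eqref{eq:seq}, its pullback to $\calT_Q$ descends to a non-zero polynomial function on $\calT_X$ with values in $\calO(\Pi)$. The bundle $\calT_X$ is trivial, so $\calO(\Pi)$ has a non-zero section on the perfection of $E_l$. Therefore
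\begin{equation}\label{eq:eff}
\text{a positive power of $\calO(\Pi)|_{E_l}$ has a non-zero section whenever $\pi_l>0$.}
\end{equation}

We deduce $\Pi=0$ by the usual proof of the negativity lemma. Assume $\Pi\ne0$, and localize $A$ at a generic point of the image of $\Pi$. The local ring has dimension $c\ge2$, and $\Pi$ now lies in the closed fiber. Take a non-zero element $h$ of the maximal ideal. Let $b>0$ be the smallest rational number such that $\Xi=b\cdot\dv(h)-\Pi$ is effective.

Let $E_l$ be a component of $\dv(h)$ that does not occur in $\Xi$. It exists by the choice of $b$, and it has $\pi_l>0$. For an ample class $\theta$, we have
\[
0\le\Xi\cdot E_l\cdot\theta^{c-2}=-\Pi\cdot E_l\cdot\theta^{c-2}\le0
\]
by \eqref{eq:eff}. Hence $E_l$ does not meet $\Xi$. Thus $\dv(h)$ has a connected component contained in the closed fiber. By Zariski's connectedness theorem, its image in the Stein factorization of $g$ is an isolated point of the zero locus of $h$. This contradicts $c\ge2$, and the induction is complete.

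We obtain a map from $A'$ to the completed local ring of $Z$ at each point of $\delta(Y)$. Hence $\calG$ is unramified along $\delta(Y)$. By the purity of the branch locus, the locus where $\calG$ ramifies is a union of connected components of the regular divisors $t_l=0$. If such a component meets a fiber of $N(-R)|_{Y_R}$, it contains this fiber and hence meets $\delta(Y)$. This proves (1) at every point of $Y$.

(2) Let $\calG_Z$ be the extension of $\calG$. It is constant with value $M_{y,r}$ along $\delta(Y)$. Since $H$ is normal, the canonical isomorphism $p_1^*\calG\cong p_2^*\calG$ extends to $p_1^*\calG_Z\cong p_2^*\calG_Z$. We work over the perfection of $Y_R$. By \eqref{eq:transl}, the pullback of $\calG_Z$ to $\calT_Q$ is invariant under translation by $\calT_{Q/X}$. The map $\calT_Q\to\calT_X$ has local sections and geometrically connected fibers. Hence this pullback descends uniquely to a smooth sheaf $\calG_{\calT}$ on $\calT_X$, trivialized along the 0-section.

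Over $Y_0$, the bundle $\calT_X$ is the product of $Y_0$ and the vector space $\calT_{X,\bar x}$. The fundamental group of this product is the product of the fundamental groups, because $Y_0$ is proper and connected \cite[X, Corollaire 1.7]{SGA1}. So over $Y_0$, the sheaf $\calG_{\calT}$ is the pullback of a sheaf $\calG_x$ on $\calT_{X,\bar x}$ whose stalk at the origin is $M_{y,r}$.

Take $i$ with $r_i>0$ and a prime $\frakq$ above $(s_i)$. Let $\calO$ be a valuation ring of $\Frac(\overline A/\frakq)$ dominating $\overline A/\frakq$. By properness, $\Spec\calO$ maps to $Y_R$, and its closed point maps to $Y_0$. By Lemma~\ref{lem:generic} and normality, the pullback of $\calG_{\calT}$ to $\calT_X\otimes\calO$ is $\bigoplus M^\psi\otimes\calL_{\omega_\psi}$. Therefore
\begin{equation}\label{eq:Gx}
\calG_x=\bigoplus_\lambda M^\lambda\otimes\calL_\lambda,\qquad M^\lambda=\bigoplus_{\omega_\psi(\bar x)=\lambda}M^\psi,
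\end{equation}
and every $\lambda$ that occurs is non-zero by cleanness. The pullback of $\calG_x$ to $\calT_{Q,\bar y}$ comes from $N_{\bar y}$. So each $\lambda$ vanishes on $\calT_{Y,\bar y}$ and defines a non-zero linear form on $N_{\bar y}$. This gives the required description of $\calG_Z$ on the fiber.

Since $\calG_x$ does not depend on $\frakq$, neither do the subspaces $M^\lambda$ in \eqref{eq:Gx}. For $\sigma\in\Aut(\overline A/A)$, let $\kappa(\sigma)$ be the residue class of the root of unity $s^r/\sigma(s^r)$. Comparing \eqref{eq:Gx} for $\frakq$ and $\sigma\frakq$, we get $\sigma M^\lambda=M^{\kappa(\sigma)\lambda}$. A power of $s^r$ is a unit times the same power of $t^R$ on $Q^{\log}$. Hence $(s^r)^{p^a}$ lies in the strict henselization of $Q^{\log}$ at $y$ for large $a$. It follows that every element of $G_y$ is the image of some $\sigma$ with $\kappa(\sigma)=1$, so it preserves each $M^\lambda$.
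\end{proof}

\section{Comparison with the Swan class}\label{sec:4}

In this section, we prove Theorem~\ref{thm:A} and its variant for arbitrary $D'$. We return to the global situation.

\subsection{Swan class}
Put $W=W_Y$. Let $C\subset C'\subset W$ be the inverse images under $p_2$ of $Y\subset Q^{\log}$ and of $Y\subset Q$. They are closed subschemes of the log product $(Y\times_SY)^\sim$, namely the inverse images of the log diagonals of $(X,D)$ and $(X,D')$. They contain the log diagonal $\Delta=Y$. We write $[C]\in\CH_d(C)$ and $[C']\in\CH_d(C')$ for the Gysin pullbacks of $[W]$.

For a closed subscheme $T$ of $(Y\times_SY)^\sim$, Kato and Saito define the localized intersection product
\[
\lp{\ \cdot\ }\colon\CH_d(T)\longrightarrow\CH_0(T\cap\Delta_F)
\]
as the difference of the even and the odd $\mathcal{T}or$ with $\calO_\Delta$ in large degree. We use the following properties.

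\begin{thm}[Kato--Saito]\label{thm:KS}\leavevmode
\begin{enumerate}
\item If $\Gamma$ is integral of dimension $d$ and $\Gamma\cap\Delta$ is supported on $Y_F$, then
\[
\lp{\Gamma}=\{c(\Omega^1_{Y/S}(\log E))^*\cap s(\Gamma\cap\Delta,\Gamma)\}_{\dim0},
\]
where $s$ denotes the Segre class.
\item If $T\subset C$, the product factors through the restriction $\CH_d(T)\to\CH_d(T_U)$.
\item We have $g_*\lp{[C']}=\deg g\cdot(-1)^d{c_d}^X_{X_F}(\Omega^1_{X/S}(\log D'))\cap[X]$, and similarly for $C$ and $D$.
\end{enumerate}
\end{thm}

Assertion (1) is the excess intersection formula \cite[Section 3.4]{KS04}. For (2), see \cite[Sections 0.4 and 4]{KS13}. Assertion (3) combines the associativity of the product with the self-intersection formula for the log diagonal; see \cite[Sections 3.3 and 3.4]{KS04} and \cite[Section 4]{KS13}.

Since $W$ is normal, the maps $p_2\colon W\to Q^{\log}$ and $W_U\xrightarrow{p_1}Y_U\to V$ define a map $W\to Q'$. Its restriction to $\Delta$ is $\iota$. For $\tau\in G$, let $C_\tau\subset C$ be the inverse image of $\tau\iota(Y)$. The set $C_\tau\cap\Delta$ is
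\[
Y_\tau=\{y\in Y\mid\tau\in G_y\}.
\]
Outside $\Sigma$, we have $Z=Q^{\log}$ and $M_{y,0}=M$. Since $M$ is faithful, Proposition~\ref{prop:kill}(1) shows that $Y_\tau\subset Y_\Sigma$ for $\tau\ne1$.

The scheme $C_U$ is the disjoint union of the $(C_\tau)_U$. Let $\gamma_\tau$ be the part of $[C]$ on $(C_\tau)_U$; it is the pullback of the graph of $\tau$. By definition \cite[Sections 0.3 and 0.4]{KS13}, the Swan class is
\begin{equation}\label{eq:Sw}
\Sw_U\calF=\frac1{\deg g}\,g_*\sum_{\tau\ne1}\bigl(n-\Tr(\tau;M)\bigr)\lp{\gamma_\tau}\in\CH_0(\Sigma).
\end{equation}
Here the Brauer trace $\Tr$ is the sum of the Teichm\"uller lifts of the eigenvalues, regarded as a complex number. Exchanging the two factors shows that $\tau$ and $\tau^{-1}$ give the same product.

\subsection{Three lemmas}
Let $W_1\to W^\natural$ be the blowup along $\Delta^\natural\cap\{t^R=0\}$. Its exceptional divisor $\calE$ is the bundle of lines in $\calT_{Q/X}\oplus\calO(R)$ over the divisor $R$ of $Y^\natural$. Let $q\colon\calE\to Y^\natural$ be the projection, and let $\Delta_1$ be the strict transform of $\Delta^\natural$. Let $W_1^\circ\supset\Delta_1$ be the open subscheme where $t^R$ generates the ideal of $\calE$. It equals $H\times_{p_1,Z}Y^\natural$, so $p_2$ maps it to $Z$.

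For a scheme $T$ of finite type over $W_1$, define $\beta\colon\CH_k(T)\to\CH_{k-d}(T\times_{W_1}\calE)$ by
\[
\beta(\alpha)=\{c(\calT_Y)(1+\calE)^{-1}\}_{d-1}\cap(\calE\cdot\alpha),
\]
where $\{\ \}_{d-1}$ is the part of degree $d-1$. This operation commutes with proper pushforward and with Gysin maps.

Let $C_1\subset W_1$ be defined by the ideal $p_2^*\calI\cdot\calO(\calE)$. It maps to $(C')^\natural$, and its normal cone is contained in $N(-\calE)|_{C_1}$. Intersecting the cone with the 0-section, we get a class $[C_1]\in\CH_d(C_1)$.

\begin{lemma}\label{lem:chern}
We have $q_*\beta[C_1]=\{c(\calT_X)(1+R)^{-1}\cap[R]\}_{\dim0}$ in $\CH_0(Y_R)$.
\end{lemma}

\begin{proof}
The subscheme $C_1\cap\calE$ is the zero locus of $\calO(\calE)|_\calE\to\calT_{Q/X}\to N$. Hence $\calE\cdot[C_1]$ has image $c_m(N(-\calE))\cap[\calE]$ in $\CH_{d-1}(\calE)$. Put $h=c_1(\calO(-\calE))$. The class $q_*(h^{m+k}\cap[\calE])$ is zero for $k<0$, and for $k\ge0$ it is $\{c(\calT_{Q/X})^{-1}(1+R)^{-1}\}_k\cap[R]$. Expanding $c_m(N(-\calE))=\sum c_a(N)h^{m-a}$, we obtain
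\[
q_*\beta[C_1]=\{c(\calT_Y)\,c(N)\,c(\calT_{Q/X})^{-1}(1+R)^{-1}\}_{d-1}\cap[R].
\]
We conclude by \eqref{eq:seq}.
\end{proof}

\begin{lemma}\label{lem:segre}
Let $\Gamma$ be an integral scheme of dimension $d$ that is finite over $C_1$. Let $(\xi,r)\in(C')^\natural$ be the image of its generic point, and let $\overline\Gamma\subset C'$ be the closure of $\xi$. Assume $\overline\Gamma\cap\Delta\subset Y_\Sigma$. Let $\rho$ be a weight on $(\overline\Gamma\cap\Delta)^\natural$ that vanishes on the image of $\Gamma\times_{W_1}\Delta_1$. Assume that $\sum_{r'\mapsto r}\rho(y,r')$ is equal to a constant $\rho(\Gamma)$ for all $y\in\overline\Gamma\cap\Delta$. Then
\[
\rho_*q_*\beta[\Gamma]=\rho(\Gamma)\cdot\deg(\Gamma/\overline\Gamma)\cdot\lp{\overline\Gamma},
\]
where the right-hand side is $0$ if $\dim\overline\Gamma<d$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:weight}, we may compute $q_*\beta[\Gamma]$ after removing from $W^\natural$ the image of $\Gamma\times_{W_1}\Delta_1$. The inverse image of $\Delta$ in $\Gamma$ is then that of $\calE$.

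Suppose that $\Gamma$ does not map into $\calE$. Then $\beta[\Gamma]$ is the 0-dimensional part of $c(\calT_Y)\cap s(\Gamma\times_W\Delta,\Gamma)$. Let $\Gamma'$ be the closure of $(\xi,r)$. By the projection formula \cite[Proposition 4.2]{Fu98}, the class $q_*\beta[\Gamma]$ is $\deg(\Gamma/\overline\Gamma)$ times the corresponding class for $\Gamma'$. Since $\Gamma'\to\overline\Gamma$ is a local isomorphism, the latter is the pullback of the class in Theorem~\ref{thm:KS}(1). Applying $\rho_*$ gives the assertion.

Suppose that $\Gamma$ maps into $\calE$. Then $\dim\overline\Gamma<d$, and
\[
\beta[\Gamma]=\bigl(c_d(\calT_Y)-c_d(\calT_Y(-\calE))\bigr)\cap[\Gamma].
\]
The first term is killed by $q_*$ because $\dim Y_R<d$. Away from $\Delta_1$, the line bundle $\calO(\calE)|_\calE$ is a subbundle of $\calT_{Q/X}$, and on $C_1$ it maps to zero in $N$. By \eqref{eq:seq}, it is a subbundle of $\calT_Y$ on the perfection of $\Gamma$. Hence the second term vanishes.
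\end{proof}

Let $Z'$ be the normalization of $Z$ in $Z_U\times_UV$, and let $\delta'\colon Y^\natural\to Z'$ be the lifting of $\delta$ compatible with $\iota$. Let $\Psi\subset Z'$ be the closed set of points at which $t^R=0$ and whose image in $Q'$ lies in $\iota(Y)$. Then
\[
\Psi_0=\Psi\times_{Z,\delta}Y^\natural=\bigcup_{\tau\in G}\tau\delta'(Y_\tau^\natural\cap Y_R).
\]
By \eqref{eq:M}, the function $\chi_\tau(y,r)=\Tr(\tau;M_{y,r})$ is a weight on $Y_\tau^\natural$. By Proposition~\ref{prop:kill}(1),
\begin{equation}\label{eq:inertia}
\text{if $\tau\delta'(y,r)=\delta'(y,r)$, then $\tau$ acts trivially on $M_{y,r}$.}
\end{equation}
So $\chi_\tau(y,r)$ depends only on the point $\tau\delta'(y,r)$. Every integral curve in $\Psi_0$ lies in one member of the union. Hence the maps $(\chi_\tau)_*$ glue to a map $\chi_*\colon\CH_0(\Psi_0)\to\CH_0(Y_\Sigma)$.

\begin{lemma}\label{lem:vanish}
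The composition $\chi_*\delta^!\colon\CH_m(\Psi)\to\CH_0(Y_\Sigma)$ is zero.
\end{lemma}

\begin{proof}
For a closed subset $T\subset Y_R$, let $\Psi_T$ be its inverse image in $\Psi$. We show that $\chi_*\delta^!$ vanishes on $\CH_m(\Psi_T)$ by noetherian induction. We may assume that $T$ is irreducible, with generic point $(\eta,r)$.

The group $G_\eta$ acts on $\Psi_T$. Let $G_1\subset G_\eta$ be the kernel of the action on $M_{\eta,r}$. By \eqref{eq:M}, it acts trivially on $M_{y,r'}$ for every $(y,r')\in T$. Hence $\chi_*\delta^!$ is invariant under $G_1$ and factors through $\CH_m(\Psi_T/G_1)$.

We apply Proposition~\ref{prop:kill} at $(\eta,r)$. Up to a universal homeomorphism, the geometric generic fiber of $\Psi_T/G_1\to T$ is the $G_\eta/G_1$-torsor over $\mathbf A^m$ defined by $\bigoplus M^\lambda\otimes\calL_\lambda$. Its connected components are isomorphic to the covering $u_k^p-u_k=\lambda_k$, where the $\lambda_k$ form a basis of the $\Fp$-span of the $\lambda$. This covering is a connected smooth subgroup of a vector group, so it is isomorphic to $\mathbf A^m$.

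If $\dim T>0$, the group $\CH_{m-\dim T}$ of the generic fiber therefore vanishes. Every class in $\CH_m(\Psi_T/G_1)$ then comes from a proper closed subset of $T$, and the induction hypothesis applies.

If $\dim T=0$, the group $\CH_m(\Psi_T/G_1)$ is generated by the irreducible components. Let $G_2\subset G_\eta/G_1$ be the monodromy group of the torsor. It acts on each $M^\lambda$ by a non-trivial character. Since $G_\eta$ preserves each $M^\lambda$, the subgroup $G_2$ is central and stabilizes every component. The image of a component under $\delta^!$ is thus invariant under $G_2$. It is killed by $\chi_*$ because $\sum_{\sigma\in G_2}\Tr(\sigma\tau;M^\lambda)=0$ for every $\tau\in G_\eta$.
\end{proof}

\subsection{Proof of the comparison}
For a non-empty subset $J\subset I-I'$, the scheme $D_J=\bigcap_{i\in J}D_i$ is smooth over $F$. We put
\[
\epsilon=(-1)^{d-1}\sum_{\emptyset\ne J\subset I-I'}c_{d-\#J}\bigl(\Omega^1_{D_J/F}(\log D')\bigr)\cap[D_J]\in\CH_0(X_F).
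\]

\begin{thm}\label{thm:comp}
Assume that $\calF$ is $D'$-clean. Then $\Sw_U\calF=c_\calF-n\epsilon$ in $\CH_0(X_F)$. If $D'=D$, we have more precisely
\begin{equation}\label{eq:onY}
\sum_{\tau\ne1}\bigl(n-\Tr(\tau;M)\bigr)\lp{\gamma_\tau}=g^*c_\calF\quad\text{in }\CH_0(Y_\Sigma),
\end{equation}
and hence $\Sw_U\calF=c_\calF$ in $\CH_0(\Sigma)$.
\end{thm}

\begin{proof}
Let $B$ be the normalization of the closure of $W_U$ in $Z\times_{(Q^{\log})^\natural}W_1$. It has dimension $d+m$, and $B\to W_1$ is an isomorphism over $W_1^\circ$. The map $W_U\to V$ defines a map $B\to Z'$ compatible with $W\to Q'$, whose restriction to $\Delta_1$ is $\delta'$.

The scheme $B\times_{W_1}\calE$ is proper over $Z$ because $\calE$ is proper over $(Q^{\log})^\natural$. It maps into $\Psi$ because $\calE$ lies over $\Delta$. So $\beta[B]$ defines a class in $\CH_m(\Psi)$, and Lemma~\ref{lem:vanish} gives
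\begin{equation}\label{eq:zero}
\chi_*\beta(\delta^![B])=\chi_*\delta^!\beta[B]=0.
\end{equation}

The scheme $B_0=B\times_{Z,\delta}Y^\natural$ is finite over $W_1$. It maps to $C_1$, since $f_k=t^Rz_k$ on $B$ and $t^R$ lies in the ideal of $\calE$. It is the union of the inverse images $B_\tau$ of the $\tau\delta'(Y^\natural)$, and $B_\tau$ lies over $C_\tau$. We represent $\delta^![B]\in\CH_d(B_0)$ by a cycle $\sum_\tau\Gamma_\tau$, with $\Gamma_\tau$ supported on $B_\tau$. Over $U$, we have $B=W$ and $Z=Q^{\log}$, so the restriction of $\Gamma_\tau$ represents $\gamma_\tau$. By \eqref{eq:zero} and the equality $\chi_1=\mu$, we have
\[
\mu_*q_*\beta(\delta^![B])=\sum_{\tau\ne1}(\mu-\chi_\tau)_*q_*\beta(\Gamma_\tau).
\]

Let $\tau\ne1$, and let $\Gamma$ be a component of $\Gamma_\tau$. We check the hypotheses of Lemma~\ref{lem:segre} for $\rho=\mu-\chi_\tau$. We have $\overline\Gamma\cap\Delta\subset Y_\tau\subset Y_\Sigma$. If $\Gamma$ meets $\Delta_1$ above $(y,r')$, then $\tau\delta'(y,r')=\delta'(y,r')$, so $\rho(y,r')=0$ by \eqref{eq:inertia}. By \eqref{eq:M}, the subspace $\bigoplus_{r'\mapsto r}M_{y,r'}=M_{p_1(\xi),r}$ does not depend on $y\in\overline\Gamma\cap\Delta$. Hence the constant $\rho(\Gamma)$ exists.

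If $\Gamma_U$ is not empty, we may take $\rho(\Gamma)=n-\Tr(\tau;M)$. Otherwise $\lp{\overline\Gamma}=0$ by Theorem~\ref{thm:KS}(2). Therefore
\begin{equation}\label{eq:B}
\mu_*q_*\beta(\delta^![B])=\sum_{\tau\ne1}\bigl(n-\Tr(\tau;M)\bigr)\lp{\gamma_\tau}.
\end{equation}

The classes $[C_1]$ and $\delta^![B]$ agree on $W_1^\circ$. Hence $[C_1]=\delta^![B]+\nu$ in $\CH_d(C_1)$ for a cycle $\nu$ supported on $C_1-W_1^\circ$. The components of $\nu$ lie over $\Sigma$ and do not meet $\Delta_1$, so Lemma~\ref{lem:segre} applies to them with $\rho=\mu$. Together with Lemma~\ref{lem:chern} and \eqref{eq:B}, this gives
\begin{equation}\label{eq:nu}
g^*c_\calF=\mu_*q_*\beta[C_1]=\sum_{\tau\ne1}\bigl(n-\Tr(\tau;M)\bigr)\lp{\gamma_\tau}+\lp{\mu_*\nu}
\end{equation}
in $\CH_0(Y_\Sigma)$. Here we push cycles forward to $(C')^\natural$ before applying $\mu_*$. If $D'=D$, then $C'=C$, and the last term vanishes by Theorem~\ref{thm:KS}(2). This proves \eqref{eq:onY}.

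We compute the last term for general $D'$. The image of $[C_1]$ in $\CH_d((C')^\natural)$ is the pullback of $[C']$, because they agree outside the center of the blowup, which has dimension $d-1$. Hence $\mu_*[C_1]=n[C']$. The class $\mu_*\delta^![B]$ is supported on $C$ and agrees with $n[C]$ over $U$. By Theorem~\ref{thm:KS}(2), we obtain
\[
\lp{\mu_*\nu}=n\cdot\bigl(\lp{[C']}-\lp{[C]}\bigr)\quad\text{in }\CH_0(Y_F).
\]
For $i\notin I'$, the residue sequence shows that adding $D_i$ to $D'$ increases ${c_d}^X_{X_F}(\Omega^1_{X/S}(\log D'))\cap[X]$ by $c_{d-1}(\Omega^1_{D_i/F}(\log D'))\cap[D_i]$. The same rule holds for the top Chern classes on the $D_J$. Adding the components one at a time and using Theorem~\ref{thm:KS}(3), we get $g_*\lp{\mu_*\nu}=\deg g\cdot n\epsilon$. The theorem follows by applying $g_*$ to \eqref{eq:nu}.
\end{proof}

\section{F-characteristic cycle}\label{sec:5}

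In this section, we define the cycle \eqref{eq:FCC}, prove the conductor formula and apply it in two situations.

\subsection{Conductor formula}
Let $D_i\subset\Sigma$. For each positive slope $r$ of $\calF$ along $D_i$, decompose the part of slope $r$ into characters $\psi$ of the ramification group of index $r$. We put $r_\psi=r$ and write $n_\psi$ for the multiplicity of $\psi$. The Frobenius pullback of the image of $\ch(\psi)$ is a line in $F\Omega^1_X(\log D')\otimes\overline F_i$.

Let $a$ be a common denominator of all the slopes. Let $\widetilde D_i$ be the normalization of $D_i$ in a finite extension over which these lines and the maps $\ch(\psi)^{\otimes a}$ are defined. Let $\widetilde L_\psi$ be the closure of the line in $FT^*X(\log D')\times_{X_F}\widetilde D_i$. We define $[L_\psi]$ as the pushforward of $[\widetilde L_\psi]$ to $FT^*X(\log D')$, divided by the degree of $\widetilde D_i\to D_i$.

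For a non-empty subset $J\subset I-I'$, let $\rmF^*T^*_{D_J}X$ be the subbundle of $FT^*X(\log D')|_{D_J}$ spanned by the $ws_i$ for $i\in J$.

\begin{definition}
For a $D'$-clean sheaf $\calF$, we define the $d$-cycle $\FCC^w_{D'}\calF$ on $FT^*X(\log D')$ by \eqref{eq:FCC}.

More generally, let $f\colon X_1\to X$ be a proper birational morphism that is an isomorphism over $U$. Assume that $X_1$ is regular, that $X_1-U$ has simple normal crossings, and that $\calF$ is $D'$-clean on $X_1$ for some $D'\subset X_1-U$. We do not assume that $\calF$ is clean on $X$. We define $\FCC^w\calF\in\CH_d(FT^*X)$ as the pushforward of the Gysin pullback of $\FCC^w_{D'}\calF$ along
\[
FT^*X\longleftarrow FT^*X\times_XX_1\longrightarrow FT^*X_1(\log D').
\]
\end{definition}

We write $0^!$ for the intersection with the 0-section.

\begin{lemma}\label{lem:zero}
If $\calF$ is $D'$-clean, then $0^!\FCC^w_{D'}\calF=p^{d-1}(c_\calF-n\epsilon)$.
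\end{lemma}

\begin{proof}
Let $\tilde x\in\widetilde D_i$ be a point above $x$. We may embed $\overline A$ in $\calO_{\overline K_i}$ so that $\overline A/\frakq$ dominates the local ring at $\tilde x$. A character $\psi$ then occurs in $\calF_{x,r}$ for exactly one $r$, because Definition~\ref{def:clean}(2) determines $r$ from $\psi$. That condition can be read on $\ch(\psi)^{\otimes a}$ and is open in $\tilde x$. Hence $\tilde x\mapsto(x,r)$ is a morphism $a_\psi\colon\widetilde D_i\to X^\natural$.

The same condition shows that $\widetilde L_\psi$ is a line subbundle with $c_1(\widetilde L_\psi)=-p\cdot a_\psi^*R$. The class $0^![\widetilde L_\psi]$ is the top Chern class of the quotient bundle, so
\[
0^![\widetilde L_\psi]=(-p)^{d-1}\{c(\calT_X)(1+a_\psi^*R)^{-1}\}_{d-1}\cap[\widetilde D_i].
\]
On the part of $\widetilde D_i^\natural$ where $r_i$ has a given positive value, the map $\mu_*$ is the sum of the restrictions $n_\psi a_\psi^*$ over the $\psi$ of that slope. Hence $\sum r_\psi n_\psi\,0^![L_\psi]=(-p)^{d-1}c_\calF$.

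The quotient of $F\Omega^1_X(\log D')|_{D_J}$ by the span of the $ws_i$ is $\rmF^*\Omega^1_{D_J/F}(\log D')$. Its top Chern class is $p^{d-\#J}$ times that of $\Omega^1_{D_J/F}(\log D')$. Hence $\sum p^{\#J-1}\,0^![\rmF^*T^*_{D_J}X]=(-p)^{d-1}\epsilon$.
\end{proof}

\begin{thm}\label{main}
If $\calF$ is $D'$-clean, then
\[
0^!\FCC^w_{D'}\calF=p^{d-1}\Sw_U\calF\quad\text{in }\CH_0(X_F).
\]
If $\calF$ is clean on a modification $X_1$ as above, then $0^!\FCC^w\calF=p^{d-1}\Sw_U\calF$, and $\FCC^w\calF$ is independent of $X_1$ and $D'$. In both cases, if $X$ is proper and $U\subset X_K$, the intersection number with the 0-section is
\[
p^{d-1}\cdot\left(\Sw_K(X_{\overline K},j_!\calF)-n\cdot\Sw_K(X_{\overline K},j_!\Lambda)\right).
\]
\end{thm}

\begin{proof}
The first equality follows from Lemma~\ref{lem:zero} and Theorem~\ref{thm:comp}. We have $0^!\FCC^w\calF=f_*0^!\FCC^w_{D'}\calF$, and the Swan class is compatible with $f_*$ by \eqref{eq:Sw}. This gives the second equality. The independence follows because $0^!$ is an isomorphism. The last assertion follows from \eqref{eq:KS}.
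\end{proof}

Suppose $d=2$ and $n=1$. The proof of \cite[Theorem 6.15]{Oo25} expresses Ooe's cycle $\FCC j_!\calF-\FCC j_!\Lambda$ in terms of Kato's logarithmic characteristic cycle. It shows that the image of this cycle under $0^!$ is $p\cdot f_*c_\calF$, where $c_\calF$ is Kato's class on a clean model. Hence the cycle represents $\FCC^w\calF$, and Theorem~\ref{main} specializes to Ooe's formula.

\subsection{Examples}
We first consider the case of good reduction. Twisting a conductor formula to detect slopes is the method used by Leal \cite{Le15} for curves.

\begin{cor}\label{cor:slope}
Assume that $F$ is algebraically closed, that $X$ is proper and smooth over $S$, that $U\subset X_K$ and that $\calF$ is $D$-clean. Let $n_r$ be the rank of the part of $\calF$ of slope $r$ along $X_F$. Let $h_r$ be the alternating sum of the dimensions of the parts of slope $r$ of the $H^k_c(U_{\overline K},\calF)$. Then $h_r=n_r\cdot\chi_c(U_{\overline K})$ for every $r\ge0$.
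\end{cor}

\begin{proof}
Let $M_a$ be a representation of $\Gal(\overline K/K)$ with a single slope $a>0$, different from the slopes of $\calF$ and of its cohomology. After enlarging $\Lambda$, such representations exist for a dense set of $a$, by induction of characters from tame extensions. The refined Swan conductors of the pullback of $M_a$ to $U$ are multiples of $d\log\pi$ for a uniformizer $\pi$ of $K$. They vanish nowhere since $X$ is smooth. Hence $\calF\otimes M_a$ is $D$-clean, with slopes $\max(r,a)$ along $X_F$.

The divisor $X_F$ is principal, the degree of $c_{d-1}(\calT_X)\cap[X_F]$ is $\chi_c(U_{\overline K})$, and $\Sw_K(X_{\overline K},j_!\Lambda)=0$. Applying Theorem~\ref{thm:comp} and \eqref{eq:KS} to $\calF\otimes M_a$, we obtain
\[
\sum_rh_r\max(r,a)=\chi_c(U_{\overline K})\sum_rn_r\max(r,a).
\]
The functions $a\mapsto\max(r,a)$ are linearly independent, so the assertion follows.
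\end{proof}

The second example is a higher-dimensional analogue of Case~1 in \cite[Section 6.3]{Oo25}. Assume that $d\ge2$, that $p>2$ and that $K$ contains a primitive $p$-th root of unity $\zeta_p$. Put $e'=p\cdot\ord_K(p)/(p-1)$. Let $X\subset\mathbf P^d_S$ be the hyperplane $z_0+\dots+z_d=0$, and let $U\subset X_K$ be defined by $z_0\cdots z_d\ne0$. Let $a_0,\dots,a_d$ and $b$ be integers prime to $p$, with $\sum a_k=0$ and $0<2b<e'$. Let $\calF$ be the Kummer sheaf of order $p$ attached to
\[
h=(1+\pi^{2b})\prod_k(z_k/a_k)^{a_k}.
\]
Its cohomology with compact support is one-dimensional and lies in degree $d-1$. It is a twist of a Jacobi sum character.

By \cite[Section 8]{KS13}, the refined Swan conductor is $d\log h/(\zeta_p-1)^p$ up to a unit. On $X_F$, it vanishes only at the closed point of the section $z=(a_k)$. In coordinates $y$ centered on this section, we have $h=(1+\pi^{2b})(1+\theta(y)+\cdots)$ with a quadratic form $\theta$ that is non-degenerate modulo $\pi$.

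We blow up the closed point of the section $b$ times. On the $k$-th exceptional divisor, with $y=\pi^ky'$, the form $\pi^{-2k}d\log h$ restricts to
\[
2k\bigl(\theta(y')+\pi^{2b-2k}\bigr)d\log\pi+d\theta(y').
\]
It vanishes only at $y'=0$ for $k<b$, and nowhere for $k=b$. The refined Swan conductor has no zero at infinity because the projective quadric $\theta=0$ is smooth. Hence $\calF$ is clean on the last blowup, with slope $e'-2k$ along the $k$-th exceptional divisor.

On $X$, the expression in Definition~\ref{def:c} has degree $e'\chi_c(U_{\overline K})=(-1)^{d-1}e'$. A blowup with exceptional divisor $E$ multiplies $c(\calT_X)$ by $(1-E)^{d-1}$ and replaces $R$ by $R-2E$. It therefore changes the degree by
\[
\deg\{(1-E)^{d-1}(1-2E)^{-1}\cap[-2E]\}_{\dim0}=-2\cdot(-1)^{d-1}.
\]
By Theorem~\ref{main}, the Swan conductor of $H^{d-1}_c(U_{\overline K},\calF)$ is $e'-2b$.

\end{document}
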